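\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Complete ionization in one dimension]{Complete Ionization of One-Dimensional Atoms and Molecules in a Laser Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a bounded potential on the line whose two tails are analytic in a wide enough sector and are either attractive, like the Coulomb potential, or of short range. We show that no bound state survives in an electric field given by a nonzero trigonometric polynomial of mean zero. The amplitude and the frequency are arbitrary, and so is the potential on any bounded interval. In particular, the soft-core atom of strong-field physics is completely ionized by every monochromatic field.
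\end{abstract}

\maketitle

\section{Introduction}
In the dipole approximation, an electron which moves on a line under a binding potential $V$ and a laser field $F(t)$ has the hamiltonian
\begin{equation}\label{ham}
H(t)=-\partial_x^2+V(x)+F(t)x .
\end{equation}
The usual choice of $V$ is the soft-core potential $-Z/\sqrt{x^2+b^2}$ of Javanainen, Eberly and Su \cite{JES}. Computations with this model showed that a stronger field may ionize more slowly \cite{SEJ}, an effect known as stabilization \cite{G}. The \emph{ionization problem} asks whether stabilization can ever be perfect: is there a periodic field in which part of the wave function stays near the nucleus forever?

For weak fields the problem was studied by Yajima \cite{Y} and by Graffi and Yajima \cite{GY}, who showed how eigenvalues turn into resonances. For fields of any size, M\o ller and Skibsted \cite{MS} proved that non-threshold bound states decay exponentially, if they exist. Complete ionization at arbitrary amplitude has been proved for certain forcings of compact support, including a class of radial forcings of the hydrogen atom \cite{CCLR, CLT}. For the dipole forcing $F(t)x$, the only such result we know of is due to Costin, Lebowitz and Stucchio \cite{CLS}. There $V$ is a single delta function, so the equation is explicitly solvable on both sides of it.

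Here we solve the ionization problem for \eqref{ham} in a class of potentials which contains the soft-core atom. Throughout, $V$ is real, bounded and measurable. For $0<\theta<\pi/2$ we write
$$\Sigma=\{\rho e^{i\alpha}\mid \rho\ge0,\ |\alpha|\le\theta\}.$$
Our two hypotheses concern only large $|x|$.
\begin{itemize}
\item[(A)] For some $\theta\in(\pi/4,\pi/2)$ and $R,\epsilon>0$, each of the two functions $x\mapsto V(\pm x)$, $x\ge R$, extends holomorphically to a neighborhood of $R+\Sigma$ and is $O(|x|^{-\epsilon})$ on $R+\Sigma$.
\item[(B)] At each end of the real line, either $V=O(|x|^{-2-\epsilon})$, or
$$V=-Z|x|^{-\mu}+O(|x|^{-1-\mu/2-\epsilon})\quad\text{with } Z>0,\ 0<\mu<2 .$$
The two ends may behave differently.
\end{itemize}

\begin{Thm}\label{main}
Assume that $V$ satisfies {\rm (A)}, and that $F\ne0$ is a real trigonometric polynomial of period $T$ and mean zero. Let $A$ be the primitive of $F$ with mean zero, and let $U(t)$ be the propagator of \eqref{ham} on $L^2(\bb R)$, with $U(0)=1$.

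1) The only possible eigenvalue of $U(T)$ is the threshold $\lambda_0=\exp(-i\int_0^TA^2\,dt)$.

2) If $V$ also satisfies {\rm (B)}, then $U(T)$ has no eigenvalue at all.

3) If $V$ also satisfies {\rm (B)}, then every state is completely ionized: for all $\Psi\in L^2(\bb R)$ and $L>0$,
\begin{equation}\label{ion}
\lim_{t_1\to\infty}\frac1{t_1}\int_0^{t_1}\!\!\int_{-L}^{L}|(U(t)\Psi)(x)|^2\,dx\,dt=0 .
\end{equation}
\end{Thm}

Both hypotheses hold for all soft-core atoms and molecular ions
$$V(x)=-\sum_{j=1}^m \frac{Z_j}{\sqrt{(x-x_j)^2+b_j^2}},\qquad Z_j,b_j>0 .$$
They also hold for $-Z/(|x|+b)$, for the P\"oschl--Teller, Woods--Saxon and exponential wells, and for every bounded potential of compact support. They fail for Gaussian wells, which decay only in sectors with $\theta<\pi/4$. Our argument is confined to dimension one, and it gives no rate in \eqref{ion}.

The idea of applying the Phragm\'en--Lindel\"of principle to a hypothetical bound state in complex time comes from Ref.~\cite{CLS}. For a general potential there is no formula from which to read off the continuation, and on the real $x$-axis the equation in the relevant time direction is a backward heat equation. We solve it instead on wedges in the complex $x$-plane, and we cross the region where $V$ is not analytic by using $x$ as the evolution variable.

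In section \ref{review}, we review the changes of frame for \eqref{ham} and write down the equations of a bound state. In section \ref{far}, we show that far from the origin a bound state decays exponentially and is analytic in both variables. In section \ref{prelim}, we continue it to the whole upper half of the time plane, with a crude bound. In section \ref{final}, we show that the continuation is very small along most vertical lines, and parts 1) and 2) follow. The standard passage from part 2) to part 3) is given in the appendix.

\section{Review of the driven atom}\label{review}
The hypotheses are preserved by the scaling $(t,x)\mapsto(\omega t,\sqrt\omega\,x)$, so we assume $T=2\pi$. From now on a prime denotes a derivative in space, and a dot a derivative in time.

\subsection{The moving frame}
Let $c$ be the primitive of $2A$ with mean zero, and put $a=i\dot c$. Thus
\begin{equation}\label{ca}
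c(t)=\sum_{|j|\le N}c_je^{-ijt},\qquad a(t)=\sum_{|j|\le N}jc_je^{-ijt},\qquad N\ge1,\quad c_N\ne0 .
\end{equation}
The Kramers--Henneberger transformation \cite{H} is the unitary operator
$$(\Gamma(t)\varphi)(x)=\exp\Big(-iA(t)x-i\int_0^tA^2\Big)\,\varphi(x+c(t)).$$
The function $\Gamma(t)\varphi(t)$ solves the Schr\"odinger equation for $H(t)$ if and only if
\begin{equation}\label{KH}
i\dot\varphi=-\varphi''+W\varphi,\qquad W(t,X):=V(X-c(t)).
\end{equation}
Since $W$ is bounded, the Dyson series gives a unitary propagator $U_1(t)$ for \eqref{KH}, and $U(t)=\Gamma(t)U_1(t)\Gamma(0)^{-1}$. In particular, $U(2\pi)$ is unitarily equivalent to $\lambda_0U_1(2\pi)$.

\subsection{The equations of a bound state}
An eigenvector of $U(2\pi)$ with eigenvalue $\lambda_0e^{-2\pi iE}$, $0\le E<1$, gives a solution $e^{-iEt}v(t,X)$ of \eqref{KH} with $v\in L^2(\bb T\times\bb R)$, where $\bb T=\bb R/2\pi\bb Z$. We put
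$$u(t,x)=v(t,x+c(t)).$$
In the sense of distributions,
\begin{align}
v''&=(W-E-i\partial_t)v,\label{veq}\\
u''-au'&=(V-E-i\partial_t)u.\label{ueq}
\end{align}
We write Fourier series in time as $f=\sum_nf_ne^{-int}$, and put $\|f\|^2=\sum|f_n|^2$. The two equations become
\begin{align}
v_n''+(E+n)v_n&=(Wv)_n,\label{vn}\\
u_n''-\sum_{|j|\le N}jc_ju_{n-j}'&=(V-E-n)u_n.\label{un}
\end{align}
Note that $v_n\in H^2(\bb R)$, so $v_n(X)\to0$ as $X\to\infty$. The channels $n\ge0$ are called open, and the channels $n<0$ closed. We set
$$k_n=\sqrt{E+n}\ \ (n\ge0),\qquad \kappa_n=\sqrt{-E-n}\ \ (n<0),\qquad \kappa=\tfrac12\sqrt{1-E},$$
so that $\kappa_n\ge2\kappa>0$.

Until the end of section \ref{final} we fix such a bound state. We assume (A), and we assume that \emph{either $E\ne0$ or {\rm (B)} holds}. The goal is to prove $u=0$. Constants may depend on $V$, $F$ and the bound state. The reflection $x\mapsto-x$ preserves the hypotheses and replaces $c$ by $-c$, so each statement about the right tail has a mirror image for the left tail.

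\section{The bound state far from the origin}\label{far}
For a closed channel and any $X_*\in\bb R$, Eq.~\eqref{vn} gives
\begin{equation}\label{closed}
v_n(X)=h_ne^{-\kappa_n(X-X_*)}-\frac1{2\kappa_n}\int_{X_*}^\infty e^{-\kappa_n|X-Y|}(Wv)_n(Y)\,dY,\qquad X\ge X_*,
\end{equation}
with constants $h_n$ depending on $X_*$. The same formula holds on the whole line if we drop the first term and integrate over $\bb R$. The diagonal operator with entries $e^{-\kappa_n|X|}/(2\kappa_n)$ has norm at most $e^{-2\kappa|X|}/(4\kappa)$. Hence $(v_n(X))_{n<0}$ is a bounded continuous function with values in $\ell^2$, and $h=(h_n)_{n<0}$ lies in $\ell^2$.

\subsection{Exponential decay}
Away from the threshold, results of the following type are known in much greater generality \cite{MS}. We give a direct proof which includes $E=0$.

\begin{Prop}\label{decay}
We have $\|v(\cdot,X)\|\le Ce^{-\kappa X}$ for large $X$.
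\end{Prop}
\begin{proof}
Choose a comparison potential $V_0$ and a weight $m$ as follows:
\begin{itemize}
\item[(i)] if $E>0$, then $V_0=V$ and $m=1$;
\item[(ii)] if $E=0$ and the right tail is of short range, then $V_0=0$ and $m=X$;
\item[(iii)] if $E=0$ and the right tail is attractive, then $V_0=-ZX^{-\mu}$ and $m=X^{\mu/2}$.
\end{itemize}
By (A) and Cauchy's estimate, $V'=O(X^{-1-\epsilon})$. So in each case there is $\delta>0$ with
$$\eta(X):=m(X)\sup_{t\in\bb R}|W(t,X)-V_0(X)|=O(X^{-1-\delta}).$$

For $n\ge0$ put $q=E+n-V_0$. Let $G_n(\cdot,Y)$ be the solution of $y''+qy=0$ with $y(Y)=0$ and $y'(Y)=-1$. We claim that, for $X_*$ large,
\begin{equation}\label{green}
|G_n(X,Y)|\le Cm(Y)\qquad (n\ge0,\ X_*\le X\le Y),
\end{equation}
and that no nonzero solution of $y''+qy=0$ tends to zero at $+\infty$. In case (ii) both claims follow from the explicit solutions. In the other cases let $y$ be a real solution and put $e=y^2+y'^2/q$, so that $e'=-q'y'^2/q^2$. In case (i), $q\ge E/2$ and $\int|q'|/q$ is bounded uniformly in $n$, so any two values of $e$ are comparable. In case (iii), $e$ is nondecreasing. In both cases $|G_n(X,Y)|^2\le C/q(Y)$, which is \eqref{green}. Moreover, if $y\ne0$, then $e$ is bounded away from zero, $y$ oscillates by Sturm's comparison theorem, and $y^2=e$ at every critical point. This proves the claim.

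Since $\eta(Y)\|v(\cdot,Y)\|$ is integrable, we obtain
\begin{equation}\label{open1}
v_n(X)=\int_X^\infty G_n(X,Y)\big((W-V_0)v\big)_n(Y)\,dY\qquad(n\ge0).
\end{equation}
Indeed, the difference of the two sides solves $y''+qy=0$ and tends to zero. It follows that $v$ is a bounded continuous function on $[X_*,\infty)$ with values in $L^2(\bb T)$.

Together, \eqref{closed} and \eqref{open1} form an equation $v=v^0+Kv$, in which $v^0$ has components $h_ne^{-\kappa_n(X-X_*)}$, $n<0$. Consider the two norms $\sup\|f(X)\|$ and $\sup e^{\kappa X}\|f(X)\|$ on $[X_*,\infty)$. In each of them $v^0$ is finite, and the norm of $K$ is at most
$$C\int_{X_*}^\infty\eta\,dX+C\sup_{t\in\bb R,\,X\ge X_*}|W|.$$
This is less than $1/2$ for $X_*$ large. So the equation has a solution of finite second norm, and it is the only solution of finite first norm.
\end{proof}

\subsection{Analytic continuation}
For $\tau\ge0$ let $\mathcal H_\tau$ be the Hilbert space of Fourier series with
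$$\|f\|_\tau^2=\sum_n(1+e^{2n\tau})|f_n|^2<\infty .$$
This is the Hardy space of periodic functions on the strip $0\le\im t\le\tau$. Multiplication by a periodic function which is holomorphic on the closed strip has norm at most its supremum there. Put
$$X_\tau=Me^{N\tau},$$
where $M\ge4$ is a large constant. By \eqref{ca}, we can arrange that
\begin{equation}\label{room}
X_\tau\pm c(t)\in R+\tfrac12X_\tau+\Sigma\qquad(0\le\im t\le\tau).
\end{equation}
For $t$ in this strip and $X\in X_\tau+\Sigma$, the function $W(t,X)$ is then holomorphic, and $|W|\le CM^{-\epsilon}$.

\begin{Prop}\label{cont}
If $M$ is large enough, the following holds for every $\tau\ge0$. The function $v$ extends continuously to
$$0\le\im t\le\tau,\qquad X\in X_\tau+1+\Sigma,$$
and is holomorphic in each variable in the interior of its range. The extension solves \eqref{veq} and satisfies $|v(t,X)|\le Ce^{-\kappa\re X}$, with $C$ independent of $\tau$.
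\end{Prop}
\begin{proof}
By Proposition \ref{decay}, we may now use the free kernel in the open channels:
\begin{equation}\label{open2}
v_n(X)=\int_0^\infty\frac{\sin k_n\xi}{k_n}\,(Wv)_n(X+\xi)\,d\xi\qquad(n\ge0).
\end{equation}
Here the kernel means $\xi$ when $k_n=0$, and its modulus never exceeds $\xi$. In the closed channels we use \eqref{closed} with $X_*=X_\tau$. Setting $X=X_\tau$ there gives $\|h\|\le Ce^{-\kappa X_\tau}$. We write the integral in \eqref{closed} as
\begin{equation}\label{closed2}
\int_{[X_\tau,X]}e^{-\kappa_n(X-Y)}(Wv)_n(Y)\,dY+\int_0^\infty e^{-\kappa_n\xi}(Wv)_n(X+\xi)\,d\xi .
\end{equation}
We again have an equation $v=v^0+Kv$, and now it makes sense for complex $X\in X_\tau+\Sigma$.

Consider the Banach space of continuous maps $f:X_\tau+\Sigma\to\mathcal H_\tau$, holomorphic in the interior, with the norm $\sup e^{\kappa\re X}\|f(X)\|_\tau$. The term $v^0$ contains only channels with $n<0$, so its norm is bounded independently of $\tau$. On the segment in \eqref{closed2} we have $|dY|\le d\re Y/\cos\theta$. All the kernels are diagonal in $n$, and therefore the norm of $K$ is at most $CM^{-\epsilon}$. We fix $M$ so that this is less than $1/2$.

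The equation thus has a solution in this space, with norm bounded uniformly in $\tau$. For real $t$ and $X$ the solution equals $v$, because $K$ is also a contraction for the norm $\sup e^{\kappa X}\|f(X)\|$ on $[X_\tau,\infty)$. Eq.~\eqref{vn} persists by analytic continuation. On $X_\tau+1+\Sigma$, Cauchy's estimate bounds $\|v''\|_\tau$ by $Ce^{-\kappa\re X}$, and then \eqref{vn} gives the same bound for $\|\partial_tv\|_\tau$. So the Fourier series of $v$ converges absolutely and uniformly on the closed strip, with the stated bound.
\end{proof}

\section{Complex time --- the preliminary part}\label{prelim}
The continuation just obtained is only available at distances of order $e^{N\im t}$ from the origin. To move inward we use \eqref{ueq}, in which $V$ is evaluated at real points even when $t$ is complex.

\subsection{The Cauchy problem in the space variable}
The next two lemmas are versions of the theorems of Cauchy--Kovalevskaya and Holmgren. What matters in the first is that its bound involves only $\re a$, and only from one side. Put $B=1+\sup|V|$.

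\begin{Lem}\label{side}
Let $D$ be the open disc $|t-t_*|<2r$, and let $I$ be a compact interval of length $L$ with one end point $x_0$. Assume that $\alpha\ge0$ and
$$\re\big(a(t)(x-x_0)\big)\le\alpha|x-x_0|\quad\text{on } D\times I .$$
Let $f$ and $g$ be bounded holomorphic functions on $D$. Then \eqref{ueq} has a unique solution $w\in C^1(D\times I)$ which is holomorphic in $t$ and has $w=f$, $w'=g$ at $x=x_0$. For $|t-t_*|<r$ it satisfies
$$|w(t,x)|\le\big(\sup|f|+L\sup|g|\big)\exp\big(\alpha L+(B+r^{-1})L^2\big).$$
If $I\subset(R,\infty)$, then $w$ is real analytic in $x$.
\end{Lem}
\begin{proof}
Put $k(t,\xi)=\int_0^\xi e^{a(t)\zeta}\,d\zeta$. The problem is equivalent to
$$w(t,x)=f(t)+k(t,x-x_0)g(t)+\int_{x_0}^xk(t,x-y)\,(V(y)-E-i\partial_t)w(t,y)\,dy .$$
For the values of $\xi$ which occur here, $|k(t,\xi)|\le|\xi|e^{\alpha|\xi|}$. To estimate the $j$-th term of the Neumann series, we shrink the disc $j$ times by $r/j$. Each application of $V-E-i\partial_t$ then costs at most $B+j/r$. So on $|t-t_*|<r$ this term is bounded by $\sup|f|+L\sup|g|$ times
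$$e^{\alpha L}\,\frac{(B+j/r)^jL^{2j}}{(2j)!}\le e^{\alpha L}\,\frac{\big((B+r^{-1})L^2\big)^j}{j!}.$$
The same computation applies to any two concentric discs. It gives convergence on all of $D$, and uniqueness. If $I\subset(R,\infty)$, then $V$ is holomorphic on a convex neighborhood of $I$. Integrating along segments, and using $|k|\le|\xi|e^{|a||\xi|}$, we see that the series converges there too.
\end{proof}

\begin{Lem}\label{holm}
Let $(d_n)_{n\in\bb Z}$ solve the system \eqref{un} on $\bb R$, with $\|d_n\|_{L^2(I)}\le C_Ie^{|n|}$ for every bounded interval $I$. If all the $d_n$ vanish on a common half-line, then they vanish identically.
\end{Lem}
\begin{proof}
We may take the half-line to be $x\ge x_0$. Let $I=[x_0-L,x_0]$, and let $\mathcal I$ denote integration from $x_0$ to $x$. Then
$$d_n=\sum_{|j|\le N}jc_j\,\mathcal Id_{n-j}+\mathcal I^2\big((V-E-n)d_n\big).$$
For the norm $|d|_J=\|e^{J(x-x_0)}d\|_{L^2(I)}$, the operator $\mathcal I$ has norm at most $1/J$. Hence
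$$|d_n|_J\le\Big(\frac CJ+\frac{B+|n|}{J^2}\Big)\max_{|m-n|\le N}|d_m|_J .$$
Take an integer $J>|n|$ and iterate this inequality $J$ times. We get
$$\|d_n\|_{L^2(I)}\le e^{JL}\,(C/J)^J\,C_Ie^{|n|+NJ},$$
with a new constant $C$. The right hand side tends to zero as $J\to\infty$.
\end{proof}

\subsection{Continuation to the upper half-plane}
\begin{Prop}\label{global}
The series $u(t,x)=\sum_nu_n(x)e^{-int}$ converges for all $x\in\bb R$ and $\im t>0$. Its sum is a $C^1$ solution of \eqref{ueq}, holomorphic in $t$, with the following properties.

1) If $0<\im t<\tau$ and $x\ge2X_\tau$, then $u(t,x)=v(t,x+c(t))$.

2) For each $t$, the function $u(t,\cdot)$ is real analytic on $(R,\infty)$.

3) For each $x$ there is a constant $C_x$ such that
\begin{equation}\label{crude}
|u(t,x)|\le\exp\big(C_xe^{2N\im t}\big)\qquad(\im t\ge1).
\end{equation}
\end{Prop}
\begin{proof}
For $x\ge2X_\tau$ and $0\le\im t\le\tau$, put $\tilde u(t,x)=v(t,x+c(t))$. By \eqref{room}, the point $x+c(t)$ lies in $X_\tau+2+\Sigma$. So Proposition \ref{cont} shows that $\tilde u$ solves \eqref{ueq}, and that $\tilde u$ and $\tilde u'$ are bounded uniformly in $\tau$. For real $t$ we have $\tilde u=u$. By Cauchy's theorem, $\tilde u_n(x)=u_n(x)$ for $x\ge2X_\tau$, where the coefficients
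$$\tilde u_n(x)=\frac1{2\pi}\int\tilde u(t,x)e^{int}\,dt$$
may be computed over a period of any horizontal line in the strip. This proves 1).

Now let $\tau\ge2$. We extend $\tilde u$ to $x<2X_\tau$ by applying Lemma \ref{side}, with $x_0=2X_\tau$, on each disc in the open strip. By uniqueness, the local solutions fit together into a periodic solution of \eqref{ueq} for $0<\im t<\tau$ and $x\in\bb R$. Its coefficients solve \eqref{un}. Computing them on the line $\im t=1$, we see that they are $O(e^{|n|})$, locally uniformly in $x$. Lemma \ref{holm}, applied to $\tilde u_n-u_n$, shows that $\tilde u_n=u_n$ everywhere. Thus $\tilde u$ is the sum of the series on the strip. As $\tau$ is arbitrary, this proves the convergence, and 2) follows from the last assertion of Lemma \ref{side}.

For 3), take $\tau=\im t+1$ and use the disc of radius $1$ about $t$. The Cauchy data are bounded, and both $L$ and $\alpha$ are $O(e^{N\tau})$.
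\end{proof}

Note that the series in Proposition \ref{global} is defined by the coefficients $u_n$ alone. The mirror image of the construction, which starts from the left tail, therefore produces the same function.

\section{Complex time --- the final part}\label{final}
Along a vertical line $t=t_0+is$ we have
\begin{equation}\label{asym}
c(t)\sim c_Ne^{-iNt_0}e^{Ns},\qquad \partial_sc(t)=a(t)\sim Nc_Ne^{-iNt_0}e^{Ns}\qquad(s\to\infty),
\end{equation}
uniformly in $t_0\in\bb R$. So the nucleus escapes to infinity in a complex direction determined by $t_0$. We sort the lines by this direction:
$$\Omega_\pm(\gamma)=\big\{t\mid\im t>0,\ |\arg(\pm c_Ne^{-iN\re t})|\le\gamma\big\}.$$

\subsection{Decay along vertical lines}
\begin{Prop}\label{small}
Let $0<\gamma<\theta$. There are positive constants $R_1$, $C$ and $\delta$ such that
$$|u(t,x)|+|u'(t,x)|\le C\exp\big(-\delta e^{N\im t}\big)\qquad\text{for } t\in\Omega_\pm(\gamma),\ \pm x\ge R_1 .$$
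\end{Prop}
\begin{proof}
By reflection, it suffices to treat the upper sign. Along the line $t=t_0+i\sigma$, Eq.~\eqref{veq} reads
\begin{equation}\label{heat}
\partial_\sigma v=-v''+(W-E)v .
\end{equation}

\emph{Step 1: the free equation on a wedge.} Let $S$ be the interior of a translate of $\Sigma$. For a bounded holomorphic function $f$ on $S$, put
$$(P_\sigma f)(X)=\frac1{i\sqrt{4\pi\sigma}}\int_{\partial\Sigma}e^{\zeta^2/(4\sigma)}f(X+\zeta)\,d\zeta\qquad(X\in S,\ \sigma>0),$$
where $\partial\Sigma$ is oriented upward. This is defined because $S+\Sigma\subset S$, and because $\re\zeta^2=|\zeta|^2\cos2\theta$ on $\partial\Sigma$, with $\cos2\theta<0$. The function $P_\sigma f$ is holomorphic on $S$, and
\begin{equation}\label{Pbound}
\sup_S|P_\sigma f|\le|\cos2\theta|^{-1/2}\sup_S|f| .
\end{equation}
Rotating the contour to the imaginary axis gives $P_\sigma1=1$, so $P_\sigma f\to f$ locally uniformly as $\sigma\to0$. Two integrations by parts give $\partial_\sigma P_\sigma f=-(P_\sigma f)''$.

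\emph{Step 2: the choice of the wedge.} Fix $t=t_0+is\in\Omega_+(\gamma)$. By \eqref{asym}, the velocity $a(t_0+i\sigma)$ lies in $\Sigma$ as soon as $\sigma$ exceeds a constant which depends only on $\gamma$, $\theta$ and $c$. Since $\Sigma$ is a convex cone, $c(t)-c(t_0+i\sigma)$ stays within a bounded distance of $\Sigma$ for $0\le\sigma\le s$. We can therefore choose $R_1>R+2$, independent of $t$, such that the open wedge
$$S=c(t)+R_1-2+\operatorname{int}\Sigma$$
satisfies
$$S\subset X_0+1+\Sigma,\qquad S-c(t_0+i\sigma)\subset R+\Sigma\quad(0\le\sigma\le s).$$

By the first inclusion and Proposition \ref{cont} with $\tau=0$, the function $v(t_0,\cdot)$ is holomorphic on $S$ and bounded there by $Ce^{-\kappa\re c(t)}$. By the second inclusion, the function $W_\sigma:=W(t_0+i\sigma,\cdot)-E$ is holomorphic on $S$ for $0\le\sigma\le s$, and is bounded independently of $t$ and $\sigma$. Using \eqref{Pbound}, we solve
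\begin{equation}\label{duh}
w(\sigma)=P_\sigma v(t_0,\cdot)+\int_0^\sigma P_{\sigma-\rho}\big(W_\rho w(\rho)\big)\,d\rho,\qquad0\le\sigma\le s,
\end{equation}
by iteration, among the bounded continuous functions on $[0,s]\times S$ which are holomorphic in $X$. The solution is unique, and
\begin{equation}\label{wbound}
\sup_S|w(s)|\le Ce^{Cs-\kappa\re c(t)}\le C'\exp(-\delta e^{Ns}).
\end{equation}
The last inequality follows from \eqref{asym}, because $\gamma<\pi/2$.

\emph{Step 3: identification with the bound state.} Take $\tau>s$, and let $S_1$ be an open translate of $\Sigma$ contained in both $S$ and $X_\tau+2+\Sigma$. By Proposition \ref{cont}, $v(t_0+i\sigma,X)$ is a classical solution of \eqref{heat} on $[0,s]\times S_1$, bounded together with its $X$-derivatives. Differentiating $P_{\sigma-\rho}v(t_0+i\rho,\cdot)$ in $\rho$ shows that it satisfies \eqref{duh} on $S_1$. The restriction of $w$ to $S_1$ satisfies the same equation, so the two functions agree there.

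Part 1) of Proposition \ref{global} now gives
$$u(t,x)=w(s,x+c(t))$$
for all sufficiently large real $x$. Both sides are real analytic for $x>R_1-2$, the left one by part 2) of that proposition. So the equality holds for all $x>R_1-2$. For $x\ge R_1$, the point $x+c(t)$ is at distance at least $2\sin\theta$ from the boundary of $S$. The assertion follows from \eqref{wbound} and Cauchy's estimate.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $\pi/4<\gamma_0<\gamma<\theta$, and let $R_1$ be as in Proposition \ref{small}. Fix $x\ge R_1$ and consider
$$f(t)=u(t,x),$$
a periodic holomorphic function on the upper half-plane. We claim that $f$ is bounded for $\im t\ge1$.

On $\Omega_+(\gamma_0)$ this follows from Proposition \ref{small}.

Next let $t_*\in\Omega_-(\gamma_0)$, with $\im t_*$ large. Let $D$ be the disc about $t_*$ of radius $2r=(\gamma-\gamma_0)/N$. Then $D\subset\Omega_-(\gamma)$, so $u(\cdot,-R_1)$ and $u'(\cdot,-R_1)$ are bounded on $D$, uniformly in $t_*$. Moreover, $\re a\le0$ on $D$, by \eqref{asym}. Thus Lemma \ref{side} applies on $I=[-R_1,x]$ with $x_0=-R_1$ and $\alpha=0$. It bounds $f(t_*)$ independently of $t_*$.

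The rest of the half-plane $\im t\ge1$ consists, up to periodicity, of $2N$ vertical half-strips of width
$$b=\frac{\pi-2\gamma_0}N<\frac\pi{2N}.$$
The function $f$ is bounded on the boundary of each of them. It also satisfies \eqref{crude}, and $2N<\pi/b$. By the Phragm\'en--Lindel\"of principle, $f$ is bounded on these half-strips too. This proves the claim.

Consequently $f$, viewed as a function of $z=e^{it}$, has a removable singularity at $z=0$. By Proposition \ref{small}, it tends to zero faster than every power of $z$ along some ray. Hence $f=0$.

We have shown that $u_n(x)=0$ for all $n$ and all $x\ge R_1$. By Lemma \ref{holm}, $u=0$. Our standing assumption was that either $E\ne0$ or (B) holds, so parts 1) and 2) are proved. Part 3) follows from part 2) and Proposition \ref{rage} below. \qed

\appendix
\section{From the absence of eigenvalues to ionization}
The following is a case of the RAGE theorem for periodic hamiltonians, due to Yajima and Kitada \cite{YK} and to Enss and Veseli\'c \cite{EV}. We include the short proof for our potentials.

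\begin{Prop}\label{rage}
If $V$ is bounded and $U(2\pi)$ has no eigenvalue, then \eqref{ion} holds for all $\Psi$ and $L$.
\end{Prop}
\begin{proof}
Put $L_1=L+\max_{\bb R}|c|$. Let $Q$ be the operator which sends $\varphi_0\in L^2(\bb R)$ to the restriction of $\varphi=U_1(\cdot)\varphi_0$ to $[0,2\pi]\times[-L_1,L_1]$.

The free Schr\"odinger group maps $L^2(\bb R)$ continuously into $L^2([0,2\pi];H^{1/2}_{\rm loc})$; this is the local smoothing estimate \cite{CS}. Since $W$ is bounded, Duhamel's formula gives the same property for $U_1$. By \eqref{KH}, $\dot\varphi$ is bounded in $L^2([0,2\pi];H^{-2})$ in terms of $\|\varphi_0\|_{L^2}$. So $Q$ is compact, by the Aubin--Lions lemma.

The unitary operator $U_1(2\pi)$ has no eigenvalue. Wiener's theorem and approximation of $Q$ by operators of finite rank therefore give
$$\lim_{m\to\infty}\frac1m\sum_{j=0}^{m-1}\|QU_1(2\pi)^j\varphi_0\|_{L^2}^2=0 .$$
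Take $\varphi_0=\Gamma(0)^{-1}\Psi$. Then $|(U(t)\Psi)(x)|=|\varphi(t,x+c(t))|$ and $U_1(t+2\pi j)=U_1(t)U_1(2\pi)^j$, so \eqref{ion} follows.
\end{proof}

\end{document}
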